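\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\q}{\mathsf q}
\newcommand{\ti}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
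\allowdisplaybreaks

\begin{document}
\title[Collapse for the vector and electrostatic Zakharov systems]{Smooth supersonic collapse for the vector and electrostatic Zakharov systems in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yin recently constructed asymptotically self-similar blow up for the scalar Zakharov system in $\R^3$. That system is the special case of the vector system in which the ratio $\al$ of transverse to longitudinal dispersion equals $1$. We prove collapse for the whole range $0<\al\le\infty$, where $\al=\infty$ is Zakharov's electrostatic system. For each $\al$ and each positive mass we construct a smooth solution of finite energy whose entire mass concentrates at one point, at the scale $(T-t)^{2/3}$. The rescaled density converges to a radial cavity. For $\al\neq1$ the field occupies a triply degenerate level of this cavity, and its polarization rotates with angular velocity of order $(T-t)^{-10/9}$. The proof is not perturbative in $\al$ and uses no spectral assumption or numerical input.
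\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Langmuir waves in a plasma are described by the system
\begin{equation}\label{eq:vec}
i\p_tE+\nabla\dv E-\al\curl\curl E=nE,\qquad \p_{tt}n-\De n=\De|E|^2
\end{equation}
for the envelope $E(t,x)\in\C^3$ of the electric field and the density fluctuation $n(t,x)\in\R$, where $x\in\R^3$. The parameter $\al$ is large in a plasma. The limit $\al\to\infty$ is the electrostatic system for $E=\nabla\varphi$,
\begin{equation}\label{eq:es}
\De(i\p_t\varphi+\De\varphi)=\dv(n\nabla\varphi),\qquad \p_{tt}n-\De n=\De|\nabla\varphi|^2 ,
\end{equation}
for which Zakharov \cite{Z} predicted the collapse of density cavities in finite time. See \cite{AF} for the limit and \cite{CCS} for a survey. We write both systems as
\begin{equation}\label{eq:Za}
i\p_tE=AE+\PP(nE),\qquad \p_{tt}n-\De n=\De|E|^2,\qquad \PP E=E .
\end{equation}
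For $\al<\infty$, $A=-\nabla\dv+\al\curl\curl$ and $\PP$ is the identity. For $\al=\infty$, $A=-\De$ and $\PP=\nabla\De^{-1}\dv$. The flow conserves the mass $\|E\|_{L^2}^2$ and the energy
\[
\la AE,E\ra+\int n|E|^2+\tfrac12\|n\|_{L^2}^2+\tfrac12\|\p_tn\|_{\dot H^{-1}}^2 .
\]

If $\al=1$, then $A=-\De$, and $E=\psi e_1$ gives the scalar Zakharov system. Blow up solutions of the scalar system were constructed by Glangetas and Merle \cite{GM} in dimension $2$ (see \cite{GLM} for their stability) and by Krieger and Schmid \cite{KS} in dimension $4$. In dimension $3$, Yin \cite{Yin} proved that each of the radial profiles of Masselin \cite{Mas} is attained by a smooth solution collapsing at the scale $(T-t)^{2/3}$. Liu \cite{Liu} then proved finite time blow up for all radial scalar solutions of negative energy, answering a question of Merle \cite{M96}.

For $\al\ne1$, collapse has been observed numerically \cite{PSSW}, but we know of no published construction of a blow up solution in $\R^3$. The radial reduction used in \cite{Mas,Yin} has no direct analogue, since a smooth radial vector field vanishes at the center of the cavity. We use instead a radial cavity sustained by a triplet of bound states. This ansatz comes from the physics literature on supersonic collapse, see Zakharov and Shur \cite{ZS} and also Malkin \cite{Mal}.

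Let $D=y\cdot\nabla$ and $H^\infty=\bigcap_mH^m$. A \emph{profile} consists of a number $\mu_0>0$, a real radial function $N_0\in H^\infty$, and a real $3\times3$ matrix field $\Phi=\PP\Phi\in H^\infty$ with $\Phi(Oy)=O\Phi(y)O^T$ for all $O\in O(3)$, such that
\begin{equation}\label{eq:profile}
\begin{gathered}
(A+\mu_0)\Phi+\PP(N_0\Phi)=0,\qquad \tfrac49(D+2)(D+\tfrac72)N_0=\De\rho,\\
\rho:=\tfrac13\tr\Phi^2,\qquad \int\rho=1 .
\end{gathered}
\end{equation}
Operators act on matrix fields column by column.

\begin{thm}\label{thm:main}
Let $0<\al\le\infty$. There is a profile with $N_0<0$ such that, for every $\mm>0$, there are $T>0$ and a solution $(E,n)\in C^\infty([0,T);H^\infty)$ of \eqref{eq:Za} with mass $\mm$, finite energy, and the following properties. Put $\lambda=\mm^{1/3}(T-t)^{2/3}$.
\begin{enumerate}
\item As $t\to T$, we have $|E(t)|^2\rightharpoonup\mm\,\delta_{x=0}$ and
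\[
\|\nabla E(t)\|_{L^2}\asymp(T-t)^{-2/3},\qquad \|n(t)\|_{L^2}\asymp(T-t)^{-1/3}.
\]
\item There are a unit vector $c_\infty\in\C^3$, a phase $\theta(t)$, and rotations $O(t)$ of angle $\Theta(t)$ about $e_3$, such that for every $m$
\begin{align*}
\big\|\mm^{-1/2}\lambda^{3/2}E(t,\lambda\,\cdot)-e^{i\theta(t)}\Phi\,O(t)c_\infty\big\|_{H^m}&\lesssim_m(T-t)^{1/9},\\
\big\|\lambda^2n(t,\lambda\,\cdot)-N_0\big\|_{H^m}&\lesssim_m(T-t)^{1/5}.
\end{align*}
Here $\lambda^2\theta'\to\mu_0$. If $\al\neq1$ then $|\Theta'|\asymp(T-t)^{-10/9}$, and if $\al=1$ then $\Theta=0$.
\item There are $n_0,n_1\in C^\infty(\R^3\setminus\{0\})$ such that for every $m$ and $r>0$
\[
\|n(t)-n_0\|_{H^m(|x|>r)}+\|\p_tn(t)-n_1\|_{H^m(|x|>r)}\lesssim_{m,r}T-t,
\]
and $\|E(t)\|_{H^m(|x|>r)}\to0$. If $\al<\infty$, the last norm is $O((T-t)^K)$ for every $K$.
\end{enumerate}
\end{thm}

\begin{rem}
For $\al=1$, any of Masselin's profiles can be used. The existence of such scalar solutions is Yin's theorem, which also gives a faster convergence rate and compactly supported $n_0,n_1$. The contribution here is the range $\al\in(0,1)\cup(1,\infty]$.
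\end{rem}

\begin{rem}
For $\al\ne1$, the intensity $|\Phi c|^2$ is not radial for any $c\neq0$, see Section~\ref{sec:spec}. Thus no fixed polarization can sustain the radial cavity. In our solutions the limiting intensity is radial only after averaging over a rotation. We do not prove uniqueness of the profile or stability of the solutions.
\end{rem}

\subsection{Strategy of the proof}\

\emph{Step 1. The profile.} We iterate the two equations in \eqref{eq:profile}. This preserves the property that $\hat\Phi(k)$ is a nonnegative matrix, so $\hat\rho$ can be treated as a probability measure. Moment estimates give a compact convex invariant set. Schauder's theorem has been used to find self-similar profiles of other equations, with other invariant sets, for instance in \cite{HQWW}.

\emph{Step 2. The polarization.} The polarization and the quadrupole moment of the density obey, to leading order, a Hamiltonian system on $\R^{16}$ with a coupling of Jahn--Teller type \cite{JT}. We find a rotating solution whose mean quadrupole vanishes, and analyze its linearization.

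\emph{Step 3. The approximate solution.} As in \cite{Yin}, analytic Fredholm theory lets us invert the linearized cavity equation without locating its spectrum. We do not match inner and outer expansions. Instead we regularize the singular perturbation terms with smoothing operators of Nash--Moser type, whose strength depends on time. One contraction then gives an error vanishing to infinite order. The nonlocal operator $\PP$ causes no additional difficulty in this scheme.

\emph{Step 4. The exact solution.} We integrate away from the blow up time and use compactness, following Merle \cite{M90}. The energy estimate adapts the spectral splitting and normal form of \cite{Yin}. Finitely many rapidly growing directions are removed by a topological argument, as in \cite{CMM}.

\subsection{Notation}
Constants may depend on $\al$ and $\mm$. We write $\la f,g\ra=\Re\int\bar f\cdot g$, and $\la c,d\ra=\Re\bar c\cdot d$ on $\C^3$. All fields and densities are even in space. Let $\mathcal H$ be the space of even $u\in L^2(\R^3;\C^3)$ with $\PP u=u$. Let $\mathsf S$ be the space of real symmetric traceless matrices, with $S:S'=\tr SS'$, and put $S_0=e_3e_3^T-\frac13I$.

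A rotation $O$ acts on functions, vector fields, vectors and matrices by $f(O^{-1}y)$, $Ou(O^{-1}y)$, $Oc$ and $OSO^T$. The generators of these actions are $\Om_1,\Om_2,\Om_3$, and $\Om=\Om_3$. We let $f^\flat$ be the average of $f$ over rotations about $e_3$, and $f^\sharp=f-f^\flat$.

The space $\X^m$ consists of those $f$ with $(1+|y|)^{|\beta|}\p^\beta f\in L^2$ for $|\beta|\le m$. An equivalent norm is
\begin{equation}\label{eq:X}
\|f\|_{H^m}+\sum\|\mathsf wf\|_{L^2},
\end{equation}
where $\mathsf w$ runs over products of at most $m$ of the operators $D,\Om_1,\Om_2,\Om_3$. Hence $\PP$ is bounded on $\X^m$. So is $f\mapsto\Om^{-1}f^\sharp$, which is a weighted average of rotations.

We call a bounded operator between Sobolev spaces \emph{regular} if it commutes with rotations and its conjugates by dilations depend smoothly, in norm, on the dilation factor. Products and inverses of regular operators are regular. Regular operators preserve regularity under $D$ and the $\Om_j$.

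\section{Preliminaries}

\subsection{Cauchy theory}
The following is standard; compare \cite{OT}. We recall an argument that covers every $\al$.

\begin{lem}\label{lem:Cauchy}
For $m\ge2$, the system \eqref{eq:Za} is locally well posed for $(E,n,\p_tn)\in H^{m+2}\times H^{m+1}\times H^m$. The solution continues in this space as long as its norm with $m=2$ stays bounded.
\end{lem}

\begin{proof}
Let $w=E+(A+L)^{-1}\PP(nE)$. If $L$ is large in terms of $\|n\|_{H^3}$, then $E\in H^{m+2}$ is a smooth function of $(w,n)\in H^{m+2}\times H^{m+1}$. With $E_1=-i((A+L)w-LE)$, the Schr\"odinger equation is equivalent to
\[
\p_tw+i(A+L)w=iLE+(A+L)^{-1}\PP(E\,\p_tn+nE_1).
\]
The right side is in $H^{m+2}$, and $\De|E|^2\in H^m$. So the system for $(w,n,\p_tn)$ is semilinear. Picard iteration and the tame product estimate give the result.
\end{proof}

\subsection{Existence of profiles}
We use the convention $f(y)=\int e^{ik\cdot y}\hat f(k)\,dk$. Let $\mathsf P_k=kk^T/|k|^2$ and $\al_0=\min(1,\al)$. Let $\mathcal E$ be the space of real $O(3)$-equivariant matrix fields with columns in $\mathcal H$. Its elements have the form
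\[
\hat\Phi(k)=\phi_\parallel(|k|)\,\mathsf P_k+\phi_\perp(|k|)\,(I-\mathsf P_k),
\]
with $\phi_\perp=0$ if $\al=\infty$. The operator $A$ multiplies $\phi_\parallel$ by $|k|^2$ and $\phi_\perp$ by $\al|k|^2$. On smooth functions, the inverse of $(D+2)(D+\frac72)$ is
\[
\mathcal Kf(y)=\frac23\int_0^1(\tau-\tau^{5/2})f(\tau y)\,d\tau .
\]
By Minkowski's inequality, $\mathcal K$, $D\mathcal K$ and $D^2\mathcal K$ are bounded on $H^m$ for $m\ge0$.

\begin{prop}\label{prop:profile}
For $0<\al\le\infty$ there is a profile with $N_0<0$ and $\hat\Phi\ge0$ as a matrix, such that $-\mu_0$ is the lowest eigenvalue of $A+\PP N_0$ on $\mathcal E$ and is simple there. Moreover, $-\hat N_0$ is a nonnegative convex function of $|k|^2$, positive near $0$.
\end{prop}

\begin{proof}
For a measure or density $\varrho$, put $M_j(\varrho)=\int|k|^jd\varrho$ and $\Gamma(\varrho)=\int\frac{|k|^4}{1+|k|^2}d\varrho$. Let $\mathcal C$ be the set of radial probability measures on $\R^3$ such that
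\begin{gather*}
\text{(a) } M_2(\varrho)\le2/\al_0,\qquad \text{(b) }\Gamma(\varrho)\ge\delta_0,\\
\text{(c) } M_{j+2}(\varrho)\le L_j\ \text{ for all integers } j\ge j_0,\qquad \text{(d) }\varrho(\{|k|<r_0\})\le\tfrac12 .
\end{gather*}
The constants $\delta_0\le\frac12$, $j_0\ge2$, $L_j\ge1$ and $r_0\le1$ will be chosen in this order. The set $\mathcal C$ is convex and weakly compact, and it contains the uniform measure on the unit sphere. By Jensen's inequality, every probability measure satisfying (a) obeys
\begin{equation}\label{eq:MG}
\Gamma\le M_2\le C\,\Gamma^{1/2}.
\end{equation}

\emph{Step 1. The map.} For $\varrho\in\mathcal C$, let
\[
V=-\frac7{M_2(\varrho)}\,\mathcal K\De\int e^{il\cdot y}d\varrho(l).
\]
Then $\hat V$ is the probability density of $\tau l$, where $\tau$ has density $\frac{14}3(\tau-\tau^{5/2})$ on $[0,1]$ and $l$ is independent with law $|l|^2\varrho/M_2(\varrho)$. Direct computation gives
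\begin{align}
\hat V(k)&=\frac7{6\pi M_2(\varrho)}\int\big(|k|^{-1}-|k|^{1/2}|l|^{-3/2}\big)_+\,d\varrho(l),\label{eq:Vhat}\\
M_j(\hat V)&=\frac7{(j+2)(j+\frac72)}\,\frac{M_{j+2}(\varrho)}{M_2(\varrho)},\label{eq:Vmom}\\
|y|^2V(y)&=\frac7{M_2(\varrho)}\int\!\!\int_0^1\tau^{1/2}\big(1-\cos(\tau|l||y|)\big)\,d\tau\,d\varrho(l).\notag
\end{align}
Thus $0<V\le\min(1,C|y|^{-2})$, and each derivative of $V$ is bounded, uniformly on $\mathcal C$. By (a) and (d), $\lim_{|y|\to\infty}|y|^2V\ge\frac76\al_0$.

Let $\chi$ be a radial cutoff to $R\le|y|\le R^2$, with dyadic transition regions. Consider the two fields $\Psi\in\mathcal E$ with columns
\[
\nabla(\chi|y|^{-1/2}y_j)\quad\text{if }\al\ge1,\qquad \curl(\chi|y|^{-1/2}e_j\times y)\quad\text{if }\al<1.
\]
As $R\to\infty$, the quotient $\la A\Psi,\Psi\ra/\|\Psi/|y|\|_{L^2}^2$ tends to $\frac{25}{36}$ and $\frac{25}{68}\al$ respectively. These limits are less than $\frac76\al_0$. Hence $A-\PP V$ has a lowest eigenvalue $-\mu\in(-1,0)$ on $\mathcal E$.

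The compact operator $(A+\mu)^{-1/2}\PP V(A+\mu)^{-1/2}$ has top eigenvalue $1$. It acts on $(\phi_\parallel,\phi_\perp)$ through kernels that are positive multiples of $\hat V(k-l)$ times $z^2$, $1-z^2$ or $1+z^2$, where $z=k\cdot l/|k||l|$. These kernels are nonnegative, and are positive almost everywhere for $|k-l|$ small. By the Perron--Frobenius theorem, the eigenvalue is simple and has an eigenfunction $\Phi$ with $\hat\Phi\geq0$. Elliptic regularity gives $\Phi\in H^\infty$. Normalize it by $\Phi(0)=\int\hat\Phi=I$, and put
\[
\phi=\tfrac13\tr\hat\Phi,\qquad \varrho'=\tfrac13\tr(\hat\Phi*\hat\Phi).
\]
Both are radial probability densities with finite moments. The eigenvalue equation gives
\begin{equation}\label{eq:eig}
(|k|^2+\mu)\phi_\parallel=\tr\big(\mathsf P_k(\hat V*\hat\Phi)\big),\qquad (\al_0|k|^2+\mu)\phi\le\hat V*\phi .
\end{equation}
The density $\varrho'$ is the law of $k+l$ under the joint density $\frac13\tr(\hat\Phi(k)\hat\Phi(l))$. This joint density is even in each variable and has both marginals equal to $\phi$. Since $|k|^4/(1+|k|^2)$ is convex, we obtain
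\begin{equation}\label{eq:rho'}
M_2(\varrho')=2M_2(\phi),\qquad\Gamma(\varrho')\ge\Gamma(\phi),\qquad\varrho'\le3\,\phi*\phi .
\end{equation}

\emph{Step 2. Conditions (a) and (b).} Integrating the inequality in \eqref{eq:eig} gives $M_2(\phi)\le1/\al_0$. So $\varrho'$ satisfies (a).

Let $F=\int\frac{|k|^2}{1+|k|^2}\hat V$. The mean of $\tau^2$ is $\frac7{22}$, so \eqref{eq:MG} gives
\[
F\ge\tfrac7{22}\,\Gamma(\varrho)/M_2(\varrho)\ge c\,\delta_0^{1/2}.
\]
Put $\mathsf F(k)=kk^T/(1+|k|^2)$ and $\mathsf G=\hat V*\mathsf F-\mathsf F$. Then $\tr\mathsf G(0)=F$. Also $|\nabla\mathsf G|\le CF$, because $\hat V$ is even and the second differences of $\nabla\mathsf F$ with step $k$ are $O(\min(1,|k|^2))$. Multiply the identity in \eqref{eq:eig} by $|k|^2/(1+|k|^2)$, integrate, and use $\mu\le1$. This gives
\[
3\Gamma(\phi)\ge\int\tr(\mathsf G\hat\Phi)\ge F\big(1-CM_1(\phi)\big)\ge F\big(1-C'\Gamma(\phi)^{1/4}\big).
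\]
Hence $\Gamma(\varrho')\ge\Gamma(\phi)\ge c\,\delta_0^{1/2}$, with $c$ depending only on $\al$. For small $\delta_0$ this is (b).

\emph{Step 3. Condition (c).} By \eqref{eq:eig},
\[
\al_0M_{j+2}(\phi)\le M_j(\hat V*\phi)\le2M_j(\hat V)+C_jM_j(\phi).
\]
Young's inequality gives $M_{j+2}(\phi)\le4\al_0^{-1}M_j(\hat V)+C_j$. Next expand $(|k|+|l|)^{j+2}$, and interpolate the mixed terms between $M_1(\phi)\le C$ and $M_{j+2}(\phi)$. With \eqref{eq:rho'} and \eqref{eq:Vmom} we get
\[
M_{j+2}(\varrho')\le6M_{j+2}(\phi)+C_jM_{j+2}(\phi)^{\frac j{j+1}}\le\frac{C}{\delta_0\,j^2}M_{j+2}(\varrho)+C_j',
\]
where $C$ is independent of $j$ and $C_j'\ge1$. Choose $j_0$ with $C\le\delta_0j_0^2/2$, and take $L_j=2C_j'$.

\emph{Step 4. Condition (d).} By (b) and (c), $\varrho(\{|l|\ge4r_1\})\ge c$ for some $r_1,c>0$. So \eqref{eq:Vhat} gives $\hat V\le C/|k|$ everywhere and $\hat V\ge c/|k|$ for $|k|\le2r_1$. These constants do not depend on $r_0$. For small $r$, let $p(r)=\int_{|k|<r}\phi$, so that $\int_{|k|<r}\hat\Phi=p(r)I$.

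If $\mu\ge r$, the inequality in \eqref{eq:eig} gives $p(r)\le Cr^2/\mu\le Cr$. If $\mu<r$, the identity in \eqref{eq:eig} gives $\phi_\parallel\ge c\,p(r)|k|^{-3}$ for $r^{1/2}\le|k|\le r_1$, while $\int\phi_\parallel\le3$. In both cases $p(r)\le C/|\log r|$. Since $\phi$ is radial, any ball of radius $r$ has $\phi$-measure at most $p(2r^{1/2})+Cr$. By \eqref{eq:rho'}, $\varrho'$ satisfies (d) if $r_0$ is small.

\emph{Step 5. Conclusion.} Weak convergence in $\mathcal C$ implies uniform convergence of $V$ and of each of its derivatives. Since $-\mu$ is simple and isolated, $\Phi$ then converges in every $H^m$. Thus $\varrho\mapsto\varrho'$ is continuous, and the Schauder--Tychonoff theorem gives a fixed point. At this point $N_0=-V$ is a positive multiple of $\mathcal K\De\tr\Phi^2$. Multiplying $\Phi$ by a constant gives both equations in \eqref{eq:profile}. Finally, the symmetry $(\Phi,N_0,\mu)\mapsto(\Phi(\ell\,\cdot),\ell^2N_0(\ell\,\cdot),\ell^2\mu)$ lets us arrange $\int\rho=1$. The assertion about $\hat N_0$ follows from \eqref{eq:Vhat}.
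\end{proof}

\subsection{Spectral properties}\label{sec:spec}
Fix this profile, and let $H_0=A+\PP N_0+\mu_0$ on $\mathcal H$. The map $c\mapsto\Phi c$ is an isometry from $\C^3$ to $\mathcal H$ that commutes with rotations. Its adjoint is denoted by $\Phi^*$. Put $q=\Phi^2-\rho I$.

\begin{lem}\label{lem:spec}
We have $H_0\ge0$ and $\ker H_0=\Phi\,\C^3$, and $0$ is an isolated point of the spectrum. The functions $\Phi,N_0$ belong to every $\X^m$. If $\al\neq1$, then $q\not\equiv0$.
\end{lem}

\begin{proof}
The essential spectrum is $[\mu_0,\infty)$. The fields $\Psi c$ with $\Psi\in\mathcal E$ and $c\in\C^3$ span a reducing subspace isomorphic to $\mathcal E\otimes\C^3$, on which Proposition~\ref{prop:profile} applies. The Cartesian components of a field in the orthogonal complement are even and orthogonal to radial functions. They therefore contain only spherical harmonics of degree at least $2$. Since $A\ge-\al_0\De$, it suffices to show that the bottom $\mathsf e$ of the spectrum of $-\al_0\De+N_0$ on harmonics of degree $2$ exceeds $-\mu_0$.

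We may assume $\mathsf e<0$. By the Funk--Hecke formula, $\mathsf e$ is then the minimum of
\[
\al_0\int|k|^2\varphi^2+\iint\hat N_0(k-l)\,\frac{3z^2-1}2\,\varphi(k)\varphi(l)\,dk\,dl,\qquad z=\frac{k\cdot l}{|k||l|},
\]
over real radial $\varphi$ with $\int\varphi^2=1$. For fixed $|k|,|l|$, the function $-\hat N_0(k-l)$ is convex in $z$. Its integral against $3z^2-1$ is thus nonnegative, as one sees by subtracting its affine interpolant at $z=\pm3^{-1/2}$. So the minimizer can be taken nonnegative.

Now test $A+\PP N_0$ on $\hat\Psi=\varphi\mathsf P_k$ if $\al\ge1$, and on $\hat\Psi=\varphi(I-\mathsf P_k)/\sqrt2$ if $\al<1$. We get the same expression with $(3z^2-1)/2$ replaced by $z^2$ or $(1+z^2)/2$. Both are strictly larger for $|z|<1$. Hence $-\mu_0<\mathsf e$.

Suppose that $D^i\Phi\in H^\infty$ for $i\le j$. Then $N_0=\frac94\mathcal K\De\rho$ satisfies $D^iN_0\in H^\infty$ for $i\le j+2$. So the conjugates of $H_0$ by dilations form a $C^{j+1}$ family of operators $H^{m+2}\to H^m$. The projections on their kernels are $C^{j+1}$ as well, whence $D^{j+1}\Phi\in H^\infty$. Induction and \eqref{eq:X} give $\Phi,N_0\in\X^m$.

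Finally, let $\al\ne1$ and suppose $q\equiv0$. As $\Phi(0)>0$, we have $\Phi=uI$ near $0$ for a radial function $u$. If $\al=\infty$, then $\curl(uc)=0$, so $u$ is constant. If $\al<\infty$, then $A(uc)=-\al\De u\,c+(\al-1)(\nabla^2u)c$ is parallel to $c$ for every $c$. So $\nabla^2u$ is a scalar matrix, and $u$ is quadratic. Both conclusions contradict $\De^2\Phi(0)=\int|k|^4\hat\Phi\neq0$.
\end{proof}

Until the last paragraph of the paper we assume $\al\ne1$. Let $R_0=H_0^{-1}(1-\Phi\Phi^*)\PP$. This is a regular operator $H^m\to H^{m+2}$, and it is bounded on $\X^m$. Define
\[
Q(c)=\Re(c\bar c^T)-\tfrac13|c|^2I\in\mathsf S,\qquad \q(f)=\int fq\in\mathsf S,\qquad q_0=q:S_0 .
\]
Then
\[
|\Phi c|^2=|c|^2\rho+q:Q(c),\qquad \Phi^*(f\Phi c)=\Big(\int f\rho\Big)c+\q(f)c .
\]
Since $\Re(c\bar c^T)$ has rank at most two, $Q(c)\ne0$ for $c\neq0$. By Schur's lemma there is $\kappa_0>0$ with $\|\nabla(q:S)\|_{L^2}^2=\kappa_0|S|^2$ for all $S\in\mathsf S$. We set $\iota(S)=-\kappa_0^{-1}\De q:S$, so that $\q(\iota(S))=S$.

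\section{Analysis in the core region}

By the symmetry $(E,n)(t)\mapsto(\bar E,n)(T-t)$, we may construct a solution on $(0,T]$ that is singular at $t=0$. Put
\[
\lambda=(\mm t^2)^{1/3},\quad y=x/\lambda,\quad s=\log(\mm^2t),\quad\ep=e^{s/9},\quad\delta=\ep^3/\mm,\quad\T=\p_s-\tfrac23D .
\]
The operator $\T$ is $t\p_t$ at fixed $x$. With $E=\mm^{1/2}\lambda^{-3/2}e^{i\theta}U(s,y)$, $n=\lambda^{-2}N(s,y)$ and $\p_t\theta=\lambda^{-2}\mu(s)$, the system becomes
\begin{equation}\label{eq:UN}
\begin{aligned}
i\ep^3(\T-1)U&=(A+\mu)U+\PP(NU),\\
(\T-\tfrac43)(\T-\tfrac73)N&=\De(|U|^2+\delta^2N).
\end{aligned}
\end{equation}
For functions of $s\in\R$ with values in $\X^m$, or in a finite dimensional space, let
\[
\|f\|_m=\sum_{j\le m}\sup_s\|\p_s^jf(s)\|_{\X^m}.
\]
We call $f$ \emph{flat} if every $\p_s^jf$ is $O(\ep^K)$ in every $\X^m$, for every $K$, as $s\to-\infty$.

\subsection{The polarization}
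Suppose that $U\approx\Phi c$ and $\q(N)\approx\ep^2h$. In a frame rotating with angular velocity $\om/\ep$, and with the dot standing for $\ep\p_s$, the leading terms of \eqref{eq:UN} suggest the system
\begin{equation}\label{eq:JT}
\dot c=-\om\Om c-i(h+\gamma)c,\qquad\dot h=-\om\Om h+p,\qquad\dot p=-\om\Om p-\kappa_0Q(c)
\end{equation}
on $\C^3\times\mathsf S\times\mathsf S\simeq\R^{16}$. For $\om=\gamma=0$ it is Hamiltonian, with energy $\la hc,c\ra+|p|^2/(2\kappa_0)$. It then conserves $|c|^2$ and the angular momenta
\[
J_j=\la i\Om_jc,c\ra+\kappa_0^{-1}\Om_jh:p .
\]
The constants $\om,\gamma$ only add a uniform rotation and a uniform change of phase. The equilibria of \eqref{eq:JT} are the points that satisfy
\begin{equation}\label{eq:hp}
h=gS_0-\kappa_0\om^{-2}\Om^{-2}Q(c)^\sharp\ \text{ for some }g\in\R,\qquad p=\om\Om h,
\end{equation}
together with $Q(c)^\flat=0$ and $i\om\Om c=(h+\gamma)c$.

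Let $e_\pm=(e_1\pm ie_2)/\sqrt2$, so that $\Om e_\pm=\mp ie_\pm$. For $c=c_+e_++c_0e_3+c_-e_-$ with $c_+,c_0\in\R$ and $c_-\in\C$, and for real $\om,\gamma,g,a,b$, define $h,p$ by \eqref{eq:hp} and put
\[
\mathcal F(c,\om,\gamma,g,a,b)=\big(i\om\Om c-(h+\gamma)c-iac-b\Om c,\ |c|^2-1,\ Q(c)^\flat,\ J_3\big).
\]
Since $Q(c)^\flat=\frac32(c_0^2-\frac13|c|^2)S_0$, this is a map between spaces of dimension $9$.

\begin{lem}\label{lem:JT}
For every large $\om=\om_*$ there are $\gamma_*$ and an equilibrium $X_*=(c_*,h_*,p_*)$ of \eqref{eq:JT}, with $|c_*|=1$ and $c_+,c_0>0$, such that:
\begin{enumerate}
\item The differential of $\mathcal F$ is invertible at the corresponding point, where $a=b=0$.
\item The linearization $\M$ of \eqref{eq:JT} at $X_*$ annihilates $\mathbf v_1=(ic_*,0,0)$ and $\mathbf v_2=\Om X_*$. The induced operator on $\R^{16}/\operatorname{span}(\mathbf v_1,\mathbf v_2)$ is diagonalizable over $\C$.
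\end{enumerate}
\end{lem}

\begin{proof}
Divide $h,\gamma,g,a,b$ by $\om$ and $p$ by $\om^2$, and rescale time. This replaces $(\om,\kappa_0)$ by $(1,\kappa)$, where $\kappa=\kappa_0\om^{-3}$ is small.

(1) At $\kappa=0$, the first component of $\mathcal F$ has the coordinates
\[
(1+\tfrac g3-\gamma-ia+ib)c_+,\qquad(-\tfrac{2g}3-\gamma-ia)c_0,\qquad(-1+\tfrac g3-\gamma-ia-ib)c_- .
\]
So the first three components have a nondegenerate zero in $(c,\gamma,g,a,b)$, at
\[
c_+^2=\tfrac23,\quad c_0^2=\tfrac13,\quad c_-=0,\quad \gamma=\tfrac23,\quad g=-1,\quad a=b=0.
\]
This zero continues analytically to small $\kappa$. The vector $i\Om c-(h+\gamma)c$ is orthogonal to $ic$. It is also orthogonal to $\Om c$, since $2\la hc,\Om c\ra=h:\Om Q(c)=0$. As $ic$ and $\Om c$ are linearly independent over $\R$, we get $a=b=0$ along the branch. On the branch, $c_-=O(\kappa)$ and
\[
J_3=\tfrac23-2|c_-|^2+\kappa|\Om^{-1}Q(c)|^2 .
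\]
Hence $J_3\ne0$ and $dJ_3/d\kappa\neq0$ for small $\kappa$. This proves (1).

(2) The symmetries give $\M\mathbf v_j=0$. The rescaled linearization $\M_\kappa$ is analytic in $\kappa$, and
\[
\M_0(d,h,p)=(-2i\,d_-e_--ihc,\ -\Om h+p,\ -\Om p).
\]
The eigenvalues of $\M_0$ are $\pm2i$, $\pm i$ and $0$, with multiplicities $3$, $2$ and $6$. We examine each cluster for small $\kappa>0$.

\emph{Near $\pm2i$.} Parametrize the three planes $d=\zeta_1e_-$, $h=\Re(\zeta_2e_-e_-^T)$ and $p=\Re(\zeta_3e_-e_-^T)$ by $\zeta_j\in\C$. Their sum is invariant under $\M_0$, which acts there by
\[
(\zeta_1,\zeta_2,\zeta_3)\mapsto-2i(\zeta_1,\zeta_2,\zeta_3)+(-\tfrac i2c_+\zeta_2,\ \zeta_3,\ 0).
\]
So $-2i$ has a single Jordan block. Its right eigenvector is the $\zeta_1$ direction, and its left eigenvector is the coordinate $\zeta_3$. The entry of $\p_\kappa\M_\kappa|_{\kappa=0}$ between them comes from the term $-Q'(c)d$, and equals $-2c_+\neq0$. Thus $\p_\kappa\det(\M_\kappa-z)\ne0$ at $(\kappa,z)=(0,-2i)$. Near this point the characteristic equation defines $\kappa$ as a nonconstant holomorphic function of $z$. The three roots are therefore simple for small $\kappa\neq0$. By conjugation the same holds near $2i$.

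\emph{Near $\pm i$.} By rotational symmetry, $\Om_1X_*$ and $\Om_2X_*$ span an invariant subspace with eigenvalues $\pm i$. The matrix $(dJ_j(\Om_lX_*))_{j,l=1,2}$ has determinant $J_3^2\ne0$. So this subspace is a plane, and $\ker dJ_1\cap\ker dJ_2$ is a complement. The complement is invariant, because $(J_1,J_2)$ rotates uniformly along the flow. It carries only one eigenvalue near each of $\pm i$. Hence these clusters are semisimple.

\emph{Near $0$.} Let $\mathcal V=\ker d|c|^2\cap\ker dJ_3$. This space has codimension $2$, since $\Om h_*\neq0$. It contains $\mathbf v_1,\mathbf v_2$ and the range of $\M$. Suppose that $X\in\mathcal V$ and $\M X=\gamma'\mathbf v_1+\om'\mathbf v_2$. After subtracting a combination of $\mathbf v_1,\mathbf v_2$, we may assume that the $e_+$ and $e_3$ coordinates of $X$ are real. Then $(X,\om',\gamma')$ solves the linearized equilibrium equations and gives an element of $\ker d\mathcal F$. By (1), $X=0$.

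So $\M$ is invertible on $\mathcal V/\operatorname{span}(\mathbf v_1,\mathbf v_2)$, and exactly two of the six small eigenvalues are nonzero. They are opposite, because the system is Hamiltonian, and hence simple. On $\R^{16}/\operatorname{span}(\mathbf v_1,\mathbf v_2)$, the eigenvalue $0$ has algebraic multiplicity $2$, and the range of $\M$ has codimension at least $2$. So $0$ is semisimple there.
\end{proof}

We fix such an $\om_*$, and write $J_*=J_3(X_*)$.

\subsection{The axisymmetric part of the cavity}
Let $BG=\frac23\sum_{j=1}^3\Phi e_j\cdot R_0(G\Phi e_j)$.

\begin{lem}\label{lem:G}
There are $\eta\in(0,\frac1{10})$, an integer $m_1$, and a linear map $(F,g)\mapsto(G,\xi)$ with the following properties. Here $F,G$ are real axisymmetric functions of $(s,y)\in\R\times\R^3$, and $g,\xi$ are real functions of $s$. We have
\begin{equation}\label{eq:G}
(\T-\tfrac{10}9)(\T-\tfrac{19}9)G+\De BG-\xi\De q_0=\De F,\qquad\q(G)=gS_0,
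\end{equation}
and $\|\ep^\eta(G,\xi)\|_m\lesssim_m\|\ep^\eta(F,g)\|_{m+m_1}$ for every $m$. If all these norms are finite, then $(\T-\frac{10}9)G\in\dot H^{-1}$ for every $s$.
\end{lem}

\begin{proof}
Replace $\p_s$ by $\sigma\in\C$, with $\Re\sigma<0$. The operator $(\frac23D+\frac{10}9-\sigma)(\frac23D+\frac{19}9-\sigma)$ has the inverse
\[
K_\sigma f=\int_0^\infty e^{\sigma r}\big(e^{-10r/9}-e^{-19r/9}\big)f(e^{-2r/3}\,\cdot)\,dr .
\]
Its norm is at most $9$ on $L^2$ and at most $9/(4m^2)$ on $\dot H^m$. If $f$ belongs to all the spaces $\X^j$, the resolvent identity gives $\sigma^2K_\sigma f\to f$ in $H^m$ as $|\sigma|\to\infty$. In particular, $K_\sigma\to0$ strongly on $H^m$.

The operator $\De B$ is bounded and regular on each $H^m$. For even $m$, the commutator $[\De^{m/2},\De B]$ maps $H^m$ to $H^1$. Split $\De B=T_1+T_2$ by restricting the output frequency to $|k|>\Lambda$ and $|k|\le\Lambda$ respectively. Then $T_2$ is compact on $H^m$, since $B$ is compact on $L^2$. Also
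\[
\Lambda^m\|T_1f\|_{L^2}\le\|T_1f\|_{\dot H^m}\le\|\De B\|_{L^2\to L^2}\|f\|_{\dot H^m}+C_m\Lambda^{-1}\|f\|_{H^m}.
\]
Use the norm $\|f\|_{L^2}+\|f\|_{\dot H^m}$. If $m\ge m_0$ is even, with $m_0$ large and even, and $\Lambda=\Lambda(m)$ is large, then $\|K_\sigma T_1\|\le\frac12$. Moreover $\|K_\sigma T_2\|\to0$ as $|\sigma|\to\infty$. Thus $I+K_\sigma\De B$ is a holomorphic Fredholm family of index $0$ on $H^m$, with uniformly bounded inverse for large $|\sigma|$. By the analytic Fredholm theorem,
\[
\mathcal G_\sigma=(I+K_\sigma\De B)^{-1}K_\sigma
\]
is meromorphic. Its poles lie in a bounded discrete set independent of $m$, since kernels decrease as $m$ increases.

As $(I+K_\sigma\De B)^{-1}\to I$ strongly, we have
\[
\Sigma(\sigma):=\int q_0\,\mathcal G_\sigma\De q_0=-\sigma^{-2}\big(\|\nabla q_0\|_{L^2}^2+o(1)\big)\qquad(|\sigma|\to\infty).
\]
So we can choose $\eta$ such that a closed strip around $\Re\sigma=-\eta/9$ avoids both that discrete set and the zeros of $\Sigma$. For axisymmetric $G$, the constraint $\q(G)=gS_0$ means $\int Gq_0=\frac23g$. On the strip, the transformed problem is therefore solved by
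\[
\xi=\Sigma(\sigma)^{-1}\Big(\tfrac23g-\int q_0\,\mathcal G_\sigma\De F\Big),\qquad G=\mathcal G_\sigma\De(F+\xi q_0).
\]

Since $K_\sigma$ commutes with dilations and rotations, $\mathcal G_\sigma$ is regular on $H^{m_0}$, uniformly on the strip. By \eqref{eq:X}, it is uniformly bounded from $\X^{m+m_0}$ to $\X^m$. The solution operator above is thus holomorphic on the strip, has norm $O(1+|\sigma|^2)$, and loses a fixed number of derivatives. After division by $(1-\sigma)^4$, it is the Laplace transform of a real kernel $\mathsf k(s)$ such that $e^{\eta s/9}\|\mathsf k(s)\|$ decays exponentially in both directions. We take $(G,\xi)=\mathsf k*(1-\p_s)^4(F,g)$. This proves \eqref{eq:G} and the estimate.

Finally, $G_1=(\T-\frac{10}9)G$ solves $(\T-\frac{19}9)G_1=\De F_1$, where $\ep^\eta(G_1,F_1)$ is bounded in $H^1$. Hence
\[
G_1(s,y)=-\int_0^\infty e^{-19r/9}(\De F_1)(s+r,e^{-2r/3}y)\,dr .
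\]
The dilation has norm $e^{15r/9}$ on $\dot H^{-1}$, so the integral converges in that space.
\end{proof}

\section{Construction of the approximate solution}

We look for an approximate solution of \eqref{eq:UN} of the form
\begin{equation}\label{eq:ansatz}
\begin{gathered}
U=e^{\Theta\Om}\underline U,\qquad\underline U=\Phi c+\ep^2W,\qquad N=N_0+\ep^2e^{\Theta\Om}N_1,\qquad N_1=\De Z+G,\\
\p_s\Theta=\om/\ep,\qquad\mu=\mu_0+\ep^2\mu_1,\qquad\mu_1=\gamma-\int N_1\rho .
\end{gathered}
\end{equation}
Here $c,\om,\gamma$ are functions of $s$, the field $W(s)\in\mathcal H$ satisfies $\Phi^*W=0$, and $Z=Z^\sharp$ and $G=G^\flat$ are real.

\begin{prop}\label{prop:ap}
These functions can be chosen so that the first equation of \eqref{eq:UN} holds up to a flat error, and the second up to the Laplacian of a flat function. Moreover $(\T-\frac43)N\in\dot H^{-1}$, and as $s\to-\infty$,
\begin{gather*}
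\big(c-c_*,\ \om-\om_*,\ \gamma-\gamma_*,\ \q(N_1)-h_*,\ \De Z-\iota(h_*^\sharp)\big)=O(\ep),\qquad (G,W)=O(\ep^{-\eta}).
\end{gather*}
These bounds hold in every $\X^m$ and for all derivatives in $s$.
\end{prop}

\begin{proof}
\emph{Step 1. A triangular system.} We add real unknowns $g,\xi,a,b$ depending on $s$, and require $c_+,c_0\in\R$. For given $f=(f_1,\dots,f_7)$, consider
\begin{equation}\label{eq:model}
\begin{aligned}
i\om\Om c-(\q(\De Z)+gS_0+\gamma)c-iac-b\Om c&=f_1,\\
|c|^2-1=f_2,\qquad Q(c)^\flat&=f_3S_0,\\
\la i\Om c,c\ra+\om\|\nabla\Om Z\|_{L^2}^2-J_*&=f_4,\\
\om^2\Om^2Z-q:Q(c)^\sharp&=f_5,\\
W+R_0(N_1\Phi c)&=f_6,
\end{aligned}
\end{equation}
together with \eqref{eq:G}, in which
\[
F=f_7+2\Re\big[\overline{\Phi c}\cdot\big(f_6-R_0((\De Z)\Phi c)\big)\big]^\flat .
\]
The functions $f_5,f_6,f_7$ satisfy the same linear constraints as $Z,W,G$ respectively.

The equation with $f_5$ determines $Z$ from $(c,\om,f_5)$. After substitution, the left sides of the first four equations reduce to $\mathcal F-(0,0,0,J_*)$ when $f_5=0$. By Lemma~\ref{lem:JT}(1), for each $s$ they determine $(c,\om,\gamma,g,a,b)$ as an analytic function of small $(f_1,\dots,f_5)\in\R^9\times H^2$. Lemma~\ref{lem:G} then gives $(G,\xi)$, and the last equation of \eqref{eq:model} gives $W$. In applying Lemma~\ref{lem:G}, we multiply $(F,g)$ by a smooth cutoff $\chi_0(s)$ that equals $1$ for $s\le-1$ and $0$ for $s\ge0$.

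In terms of this solution, put $Y=-i\ep(\T-1)\underline U+\ep^2(N_1+\mu_1-i\om\Om)W$ and
\begin{align*}
\mathcal P_1&=\Phi^*Y,\qquad\mathcal P_2=-\ep^4\|W\|_{L^2}^2,\qquad\mathcal P_3=\ep^2\xi,\qquad\mathcal P_6=-R_0Y,\\
\mathcal P_4&=-\ep^4\la i\Om W,W\ra-\ep\la\nabla\Om Z,\nabla(\T+\tfrac29)Z\ra,\\
\mathcal P_5&=(|\underline U|^2-|\Phi c|^2)^\sharp-\ep\big(\p_s\om+2\om(\T-\tfrac13)\big)\Om Z-\ep^2\big((\T+\tfrac29)(\T-\tfrac79)-\delta^2\De\big)Z,\\
\mathcal P_7&=\ep^2\big((|W|^2)^\flat-\|W\|_{L^2}^2(\rho-\ep^2BG)-\xi B'G\big)+\delta^2(\ep^{-2}N_0+G),
\end{align*}
where $B'G=2\sum_j(S_0)_{jj}\Phi e_j\cdot R_0(G\Phi e_j)$. Let $\mathcal P(f)=\chi_0\,(\mathcal P_1,\dots,\mathcal P_7)$.

Every term of $\mathcal P$ carries a factor $\ep$. The terms that involve $(G,\xi,W)$ have degree at most $3$ in these unknowns, and carry a factor $\ep^2$. Since $3\eta<1$, there are $m_*$ and $r>0$ such that $\mathcal P$ is defined on the ball $\|f\|_{m_*}\le r$ and has the following property. For each $m\ge0$, the map $f\mapsto\ep^{-1}\mathcal P(f)$ is bounded and Lipschitz from $\|\cdot\|_{m+m_*}$ to $\|\cdot\|_m$, on subsets of this ball that are bounded for $\|\cdot\|_{m+m_*}$.

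\emph{Step 2. Solving $f=\mathcal P(f)$ up to a flat error.} There are smoothing operators $S_\varsigma$, $0<\varsigma\le1$, that preserve the linear constraints and satisfy
\[
\|S_\varsigma f\|_{m+j}\lesssim_{m,j}\varsigma^{-2j}\|f\|_m,\qquad\|f-S_\varsigma f\|_m\lesssim_{m,j}\varsigma^j\|f\|_{m+j}.
\]
To construct them, decompose dyadically in $y$ and rescale each piece to unit size, so that its $\X^m$ norm becomes a multiple of the $H^m$ norm. Apply a smooth cutoff to frequencies at most $1/\varsigma$ in $(s,y)$. Then localize again, sum the pieces, and project onto the constraints.

Choose $\chi\in C_c^\infty(\R)$ with $\sum_{l\in\mathbb Z}\chi(s+l)^2=1$, and put
\[
\mathcal Sf=\sum_{l\ge l_0}\chi(s+l)\,S_{\varsigma_l}\big(\chi(\cdot+l)f\big),\qquad\varsigma_l^{2(m_*+1)}=e^{-l/18}.
\]
On the support of the $l$th term we have $\ep\asymp e^{-l/9}$. Hence
\[
\|\mathcal S(\ep f)\|_{m+m_*+1}\lesssim_me^{-l_0/18}\|f\|_m .
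\]
For large $l_0$, the map $\mathcal S\mathcal P$ is a contraction of the ball $\|f\|_{m_*}\le r$. Let $f$ be its fixed point. Since $\mathcal S\mathcal P$ gains one derivative, all the norms $\|f\|_m$ are finite. As $\varsigma_l$ is comparable to a positive power of $\ep$, the difference $f-\mathcal P(f)=(\mathcal S-1)\mathcal P(f)$ is flat. In particular $f=O(\ep)$, and the stated bounds follow from Step 1.

\emph{Step 3. Estimates on the error.} Identities in this step hold up to flat terms. Since $f_2=\mathcal P_2$ and $f_3=\mathcal P_3$, we have
\[
2\Re\big[\overline{\Phi c}\cdot R_0(G\Phi c)\big]^\flat=(1-\ep^4\|W\|_{L^2}^2)BG+\ep^2\xi B'G .
\]
With $f_7=\mathcal P_7$ and the equation for $W$, this gives
\[
F-BG+\xi q_0=\ep^{-2}\big((|U|^2)^\flat-\rho+\delta^2N^\flat\big).
\]
By \eqref{eq:G} and \eqref{eq:profile}, the axisymmetric part of the wave equation holds, with an error of the required form.

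Let $(E,n)$ correspond to $(U,N)$, and let $\zeta(t,x)=\ep^2(e^{\Theta\Om}Z)(s,y)$. Then $n^\sharp=\De\zeta$, and the identity $f_5=\mathcal P_5$ says that
\[
\p_{tt}\zeta-\De\zeta=(|E|^2)^\sharp.
\]
This gives the rest of the wave equation.

By $f_1=\mathcal P_1$ and $f_6=\mathcal P_6$, the Schr\"odinger error is
\[
\mathsf r:=i\p_tE-AE-\PP(nE)=\mm^{1/2}\lambda^{-7/2}\ep^2e^{i\theta}\,\Phi\,e^{\Theta\Om}(iac+b\Om c).
\]
We remove $a$ and $b$ by the balance laws for mass and angular momentum:
\[
\frac d{dt}\|E\|_{L^2}^2=2\la iE,\mathsf r\ra,\qquad\frac d{dt}\big(\la i\Om E,E\ra+\la\nabla\Om\zeta,\nabla\p_t\zeta\ra\big)=-2\la\Om E,\mathsf r\ra .
\]
By $f_2=\mathcal P_2$ and $f_4=\mathcal P_4$, the two differentiated quantities equal $\mm$ and $\mm J_*$. So the inner products of $iac+b\Om c$ with $ic$ and with $\Om c$ are flat. Since $ic_*$ and $\Om c_*$ are independent over $\R$, the functions $a$ and $b$ are flat.

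It remains to check that $(\T-\frac43)N\in\dot H^{-1}$. The contribution of $Z$ is a Laplacian, and that of $G$ is covered by Lemma~\ref{lem:G}. Finally, $(D+2)N_0=\frac94\int_0^1\tau^{5/2}(\De\rho)(\tau\,\cdot)\,d\tau$ converges in $\dot H^{-1}$.
\end{proof}

\section{Construction of smooth solutions}

\subsection{Decomposition of the perturbation}
Let $(U,N,\mu)$ be given by Proposition~\ref{prop:ap}. Put $P=(\T-\frac43)N$ and $H=A+\PP N+\mu$. Throughout this section $s\le s_0$, with $s_0$ very negative. Bounds on background quantities hold in every $H^m$. From \eqref{eq:ansatz}, for $j\le2$,
\[
(N-N_0,\mu-\mu_0)=O(\ep^{3/2}),\qquad(\T^jN,\p_s^j\mu)=O(1),\qquad\T^j(U,\Om U)=O(\ep^{-j}),
\]
and
\begin{equation}\label{eq:back}
\begin{aligned}
e^{-\Theta\Om}\big(U,\ \Om U,\ \ep^{-2}\Phi^*H\Phi\big)&=\big(\Phi c_*,\ \Phi\Om c_*,\ h_*+\gamma_*\big)+O(\ep),\\
e^{-\Theta\Om}\big(\ep^{-2}\Om N,\ \ep^{-1}\Om P\big)&=\big(\iota(\Om h_*),\ \iota(\Om p_*)\big)+O(\ep).
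\end{aligned}
\end{equation}

Let $\Pi$ be the spectral projection of $H$ on its three eigenvalues near $0$. Put $\Pi^\perp=1-\Pi$, $R=H^{-1}\Pi^\perp\PP$ and $\Pi'=[\T,\Pi]$. The commutators $[\T,H]=\frac43A+\PP(\T N)+\p_s\mu$ and $[\T,[\T,H]]$ are uniformly bounded from $H^{m+2}$ to $H^m$. By the resolvent formula, $\Pi'$ and $[\T,\Pi']$ are uniformly bounded from $L^2$ to $H^m$, and $R$ and $[\T,R]$ from $H^m$ to $H^{m+2}$.

The columns of $\Psi=\Pi\Phi(\Phi^*\Pi\Phi)^{-1/2}$ form a real orthonormal basis of the range of $\Pi$. We have $\Psi-\Phi=O(\ep^{3/2})$, and $\T^j\Psi=O(1)$ for $j\le2$. Moreover,
\begin{equation}\label{eq:perp}
\Psi^*H\Psi=\Phi^*H\Phi+O(\ep^3),\qquad\Pi^\perp U=O(\ep^3),\qquad\Pi^\perp\Om U=O(\ep^2).
\end{equation}
The first bound follows from $H\Phi=O(\ep^{3/2})$. For the second, $\Pi^\perp U=i\ep^3R(\T-1)U$ up to a flat term. This gives $\T\Pi^\perp U=O(\ep)$, hence $\Pi^\perp\T U=O(1)$, and we insert this in the same identity. The third follows by applying $\Om$ to the Schr\"odinger equation. We write $\Psi^T\Psi=\ti\rho I+\ti q$ with $\ti q$ traceless, so that $\ti q=q+O(\ep^{3/2})$.

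Let $(U+\ti u,N+\ti v)$ be an exact $H^\infty$ solution of \eqref{eq:UN}. We decompose
\[
\ti u=u+\vartheta_1iU+\vartheta_2\Om U,\qquad\ti v=v+\vartheta_2\Om N,\qquad(\T-\tfrac43)\ti v=\pi+\vartheta_2\Om P,
\]
and $u=\Psi d+u^\perp$ with $\Pi u^\perp=0$. Define $X=e^{-\Theta\Om}(x_1,x_2,x_3)\in\C^3\times\mathsf S\times\mathsf S$ by
\[
x_1=\ep d,\qquad x_2=\ep^{-1}\int v\ti q,\qquad x_3=\int\big(\pi\ti q+v(\T-\tfrac23)\ti q\big).
\]
Choose $\Lambda>0$ such that $-\Lambda$ is not an eigenvalue of $\M$, and real linear forms $\ell_1,\ell_2$ with $\ell_j(\mathbf v_l)=\Lambda\delta_{jl}$. We determine the real functions $\vartheta_j$ from their initial values by the linear ODE
\begin{equation}\label{eq:mod}
\vartheta_1'=\ep^{-2}\ell_1(X)-\ep^{-3}\int v\ti\rho,\qquad\vartheta_2'=\ep^{-2}\ell_2(X),
\end{equation}
where $\vartheta_j'=\p_s\vartheta_j$. As long as the $\vartheta_j$ are bounded, the following equations hold up to flat terms:
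\begin{equation}\label{eq:uv}
\begin{aligned}
i\ep^3(\T-1)u&=Hu+\PP(vU+\ti v\ti u)-i\ep^3(\vartheta_1'iU+\vartheta_2'\Om U),\\
(\T-\tfrac43)v&=\pi-\vartheta_2'\Om N,\\
(\T-\tfrac73)\pi&=\delta^2\De v+\De(2\Re\bar U\cdot u+|\ti u|^2)-\vartheta_2'\Om P .
\end{aligned}
\end{equation}

By Lemma~\ref{lem:JT}(2), the operator $\ti\M=\M-\mathbf v_1\ell_1-\mathbf v_2\ell_2$ is diagonalizable. Split $X=X_++X_-$ according to its eigenvalues with positive and with nonpositive real part. Choose inner products on the two subspaces such that $(\ti\M X_-,X_-)\le0$ and $(\ti\M X_+,X_+)\ge2c_1|X_+|^2$ for some $c_1>0$.

\subsection{Energy estimates}
We introduce the unknowns
\begin{gather*}
F=\Pi^\perp\PP(vU+\ti v\ti u)-i\ep^3\Pi'\Psi d,\qquad w=u^\perp+RF+i\ep^3R^2\big(v(\T-1)U\big),\\
\pi_1=\pi-\iota(x_3),\qquad \mathfrak d=\|U+\ti u\|_{L^2}^2-1 .
\end{gather*}
Note that $\Pi F=0$, and that $\mathfrak d$ is constant by conservation of mass. For even $m\ge2$, let $\N_m=\Y_m+|X_+|$, where
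\begin{align*}
\Y_m^2={}&|X_-|^2+\|(H+1)^{\frac m2+1}w\|_{L^2}^2+\|v\|_{H^m}^2+\|\pi_1\|_{H^m}^2+\delta^2\|\nabla v\|_{H^m}^2\\
&+\ep^6(\vartheta_1^2+\vartheta_2^2)+\mathfrak d^2 .
\end{align*}

\begin{lem}\label{lem:energy}
As long as $\N_2\le\ep^9$, we have, for every even $m\ge2$ and every $K$,
\begin{align*}
\p_s\Y_m&\le C_m\N_m+C_{m,K}e^{Ks},\\
\p_s|X_+|&\ge c_1\ep^{-1}|X_+|-C\Y_2-C_Ke^{Ks}.
\end{align*}
\end{lem}

\begin{proof}
We omit flat terms. We use the identities
\begin{equation}\label{eq:ibp}
\begin{aligned}
\p_s\int fg&=\int g\,(\T-a)f+\int f\,(\T-2+a)g\qquad(a\in\R),\\
\p_s\|\p^\beta f\|_{L^2}^2&=2\la\p^\beta\T f,\p^\beta f\ra+(\tfrac43|\beta|-2)\|\p^\beta f\|_{L^2}^2 .
\end{aligned}
\end{equation}
They follow by returning to the variables $(t,x)$, and require no spatial weights.

\emph{Step 1. Sizes and nonlinear terms.} The definitions, \eqref{eq:back}, \eqref{eq:mod} and \eqref{eq:uv} give
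\[
\ep|d|+\ep^3|\vartheta_1'|+\ep^2|\vartheta_2'|\lesssim\N_2,\qquad\|(v,\pi,\T v)\|_{H^m}+\ep^3\|(\ti v,\T\ti v)\|_{H^m}\lesssim\N_m .
\]
They also give $\|u^\perp\|_{H^{m+2}}\lesssim\N_m+\|\ti v\ti u\|_{H^m}$ and $\|\ti u\|_{H^{m+2}}\lesssim\|u^\perp\|_{H^{m+2}}+\ep^{-3}\N_m$. We use
\[
\|\ti v\ti u\|_{H^m}\lesssim\|\ti v\|_{H^m}\|\ti u\|_{H^2}+\|\ti v\|_{H^2}\|\ti u\|_{H^m},\qquad\|\ti v\|_{H^2}\lesssim\ep^6.
\]
By absorption for $m=2$, and then by induction on $m$, we obtain
\[
\|u^\perp\|_{H^{m+2}}+\ep^3\|\ti u\|_{H^{m+2}}\lesssim\N_m.
\]
The equation for $\ti u$ now gives $\|\T\ti u\|_{H^m}\lesssim\ep^{-6}\N_m$. Therefore
\[
\ep^{-3}\|\ti v\ti u\|_{H^m}+\|\T(\ti v\ti u)\|_{H^m}+\|\De|\ti u|^2\|_{H^m}\lesssim\ep^{-9}\N_2\N_m\le\N_m .
\]

\emph{Step 2. The wave source.} Let $\ti c=\Psi^*U=e^{\Theta\Om}c_*+O(\ep)$. Since $U$ is orthogonal to $iU$ and $\Om U$, we have $2\la U,u\ra=\mathfrak d-\|\ti u\|_{L^2}^2=O(\N_2)$. Hence $\la\ti c,d\ra=O(\N_2)$, which improves the bound on $d$ by a factor $\ep$. It follows that, in $H^{m+2}$,
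\begin{align*}
2\Re\bar U\cdot u&=2\ti\rho\la\ti c,d\ra+\ti q:Q'(\ti c)d+O(\N_m)\\
&=\ep^{-1}q:e^{\Theta\Om}\big(Q'(c_*)X_1\big)+O(\N_m).
\end{align*}
By \eqref{eq:back}, the last equation of \eqref{eq:uv} becomes, in $H^m$,
\begin{equation}\label{eq:pi}
\begin{gathered}
\T\pi=\delta^2\De v+\ep^{-1}\iota(z)+O(\N_m),\\
z=-e^{\Theta\Om}\big(\kappa_0Q'(c_*)X_1+\ell_2(X)\Om p_*\big).
\end{gathered}
\end{equation}

\emph{Step 3. The finite dimensional part.} Apply $\Psi^*$ to the first equation of \eqref{eq:uv}. By \eqref{eq:perp},
\[
\Psi^*(vU)=\Big(\int v\ti\rho\Big)\ti c+\ep x_2\ti c+O(\ep^3\N_2).
\]
The first term is cancelled by our choice of $\vartheta_1'$. The term $((\T-1)\Psi)^*u$ in $\p_sd$ contributes $O(\N_2)$ to $\p_sx_1$. For $x_2$ and $x_3$ we use \eqref{eq:ibp} with $a=\frac43$, and \eqref{eq:pi}. By \eqref{eq:back} and \eqref{eq:perp}, the result is
\begin{align*}
\ep\,e^{-\Theta\Om}\p_sx_1&=-i(h_*+\gamma_*)X_1-iX_2c_*-\ell_1(X)ic_*-\ell_2(X)\Om c_*+O(\ep\N_2),\\
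\ep\,e^{-\Theta\Om}\p_sx_2&=X_3-\ell_2(X)\Om h_*+O(\ep\N_2),\\
\ep\,\p_sx_3&=z+O(\ep\N_2).
\end{align*}
Since $\ep\p_s\Theta=\om_*+O(\ep)$, these equations say that
\[
\p_sX=\ep^{-1}\ti\M X+O(\N_2).
\]
This proves the inequality for $X_+$, and gives $\p_s|X_-|\le C\N_2$.

\emph{Step 4. The wave part.} The singular terms in \eqref{eq:pi} and in $\T\iota(x_3)$ cancel. Thus $\T\pi_1=\delta^2\De v+O(\N_m)$ in $H^m$. Also $(\T-\frac43)v=\pi_1+O(\N_2)$, with the remainder bounded in $H^{m+1}$. By \eqref{eq:ibp}, the derivative of the three wave terms in $\Y_m^2$ is $O(\Y_m\N_m)$.

\emph{Step 5. The Schr\"odinger part.} Apply $\Pi^\perp$ to the first equation of \eqref{eq:uv}. By \eqref{eq:perp},
\[
i\ep^3(\T-1)u^\perp=Hu^\perp+F+O(\ep^3\N_m)\quad\text{in }H^{m+2}.
\]
Step 3 gives $\ep^3\p_sd=O(\N_2)$. Together with Step 1, this yields, in $H^{m+2}$,
\[
\T(RF)=R\big(v(\T-1)U\big)+O(\N_m),\qquad\T R^2\big(v(\T-1)U\big)=O(\ep^{-2}\N_m).
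\]
Hence $i\ep^3(\T-1)w=Hw+O(\ep^3\N_m)$ in $H^{m+2}$. The operator $H$ is self-adjoint, and $[\T,(H+1)^{m/2+1}]$ is uniformly bounded from $H^{m+2}$ to $L^2$. So the derivative of the $w$ term in $\Y_m^2$ is $O(\Y_m\N_m)$. The same holds for the $\vartheta_j$ terms, by Step 1.
\end{proof}

\subsection{Construction of the exact solution}
Let $(E^{\rm ap},n^{\rm ap})$ be the approximate solution in the variables $(t,x)$.

\begin{prop}\label{prop:exact}
There are $T>0$ and a solution $(E,n)\in C^\infty((0,T];H^\infty)$ of \eqref{eq:Za} such that, for all $m$ and $K$,
\begin{equation}\label{eq:close}
\|E-E^{\rm ap}\|_{H^m}+\|n-n^{\rm ap}\|_{H^m}+\|\p_t(n-n^{\rm ap})\|_{H^m}\lesssim_{m,K}t^K .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Data.} Let $s_j\to-\infty$. At $s=s_j$ we take
\[
\vartheta_1=\vartheta_2=0,\qquad u=\ep^{-1}\Psi z_1,\qquad v=\ep\,\iota(z_2),\qquad\pi=\iota(z_3),
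\]
where $(z_1,z_2,z_3)\in\C^3\times\mathsf S\times\mathsf S$. The linear map $(z_1,z_2,z_3)\mapsto X(s_j)$ is $e^{-\Theta\Om}+O(\ep)$, so it is invertible. We impose $X_-(s_j)=0$, and let $X_+(s_j)$ range over the closed ball of radius $e^{K_0s_j}$, where $K_0\ge2$.

The form $X\mapsto\la c_*,X_1\ra$ vanishes on the range of $\ti\M$, and hence on $X(s_j)$. This gives $|\mathfrak d|\lesssim|X(s_j)|$ up to a flat term. The other terms of $\Y_m$ are estimated directly, and we obtain
\begin{equation}\label{eq:data}
\Y_m(s_j)\le C_m|X_+(s_j)|+C_{m,K}e^{Ks_j}.
\end{equation}
In particular $\Y_2(s_j)\le C_*e^{K_0s_j}$ for large $j$, with $C_*$ independent of $K_0$.

\emph{Step 2. The growing directions.} Consider the bounds
\begin{equation}\label{eq:boot}
\Y_2\le2C_*e^{K_0s},\qquad|X_+|\le e^{K_0s}.
\end{equation}
Take $K_0$ large, and then $s_0$ very negative. The bounds imply $\N_2\le e^s=\ep^9$. So while they hold, the solution continues by Lemma~\ref{lem:Cauchy}, and Lemma~\ref{lem:energy} applies. By that lemma, $e^{-K_0s}\Y_2$ would be strictly decreasing at a time of equality in the first bound, so equality never occurs. At a time of equality in the second bound, $e^{-K_0s}|X_+|$ has positive derivative.

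Suppose that for all data in the ball the second equality occurs before $s_0$. By transversality the exit time is continuous, and it equals $s_j$ on the boundary sphere. The normalized value of $X_+$ at the exit time is then a retraction of the ball onto its boundary, which is impossible. Hence, for each large $j$, some solution satisfies \eqref{eq:boot} on $[s_j,s_0]$.

\emph{Step 3. Uniform bounds.} Fix $m$, and take $K$ large in terms of $m$. Choose $\bar s\le s_0$ such that $c_1\ep^{-1}\ge2K$ for $s\le\bar s$. Let $\mathsf x$ and $\mathsf y$ be the suprema of $e^{-Ks}|X_+|$ and $e^{-Ks}\Y_m$ on $[s_j,\bar s]$. Integrate the second inequality of Lemma~\ref{lem:energy} backward from $\bar s$. Integrate the first forward from $s_j$, using \eqref{eq:data}. This gives
\[
\mathsf x\le C_{m,K}+C_mK^{-1}\mathsf y,\qquad\mathsf y\le C_{m,K}+C_m\mathsf x+C_mK^{-1}\mathsf y .
\]
So $\mathsf x$ and $\mathsf y$ are bounded independently of $j$. Gronwall's inequality extends the bound to $[\bar s,s_0]$. By Step 1 of the proof of Lemma~\ref{lem:energy}, the $j$th solution satisfies \eqref{eq:close} on its interval, with constants independent of $j$.

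The equations also bound the time derivatives on compact subsets of $(0,T]$, where $T=\mm^{-2}e^{s_0}$. A subsequence therefore converges in $C^\infty_{\rm loc}$, and weakly in every $H^m$ at each time. The limit solves \eqref{eq:Za} and satisfies \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\al\neq1$, and take the solution of Proposition~\ref{prop:exact}. Its mass is constant and tends to $\mm$ as $t\to0$. By Proposition~\ref{prop:ap} and \eqref{eq:close}, $\p_{tt}(n-n^{\rm ap})=\De\mathsf f$ with $\mathsf f$ bounded in $H^1$. Integrating from $t=0$ gives $\p_t(n-n^{\rm ap})\in\dot H^{-1}$. Since $\p_tn^{\rm ap}\in\dot H^{-1}$, the energy is finite.

After time reversal, (1) and (2) follow from \eqref{eq:ansatz}, Proposition~\ref{prop:ap} and \eqref{eq:close}, with $c_\infty=\bar c_*$. Here we use $\ep\asymp t^{1/9}$ and $(2-\eta)/9>1/5$.

For (3), recall that $U$ is bounded in every $\X^m$. So $E$ is bounded in $H^m(|x|>r)$ for every $m$ and $r>0$. By (2) it tends to $0$ in $L^2(|x|>r)$, and hence in $H^m(|x|>r)$ by interpolation. Finite speed of propagation for the wave equation now bounds $n$, $\p_tn$ and $\p_{tt}n$ in $H^m(|x|>2r)$. This gives $n_0,n_1$ and the stated rate. If $\al<\infty$, the equations are local. Then each $\p_t^jE$ is a polynomial in spatial derivatives of $E,\bar E,n,\p_tn$, and every monomial contains a factor $\p^\beta E$. So all time derivatives of $E$ tend to $0$ in $H^m(|x|>r)$, and Taylor's formula gives decay of every order.

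Finally, let $\al=1$. Masselin \cite{Mas} constructed infinitely many smooth radial solutions $(\phi,N_0)$ of
\[
(-\De+1+N_0)\phi=0,\qquad\tfrac49(D+2)(D+\tfrac72)N_0=\De\phi^2,\qquad\phi>0>N_0,
\]
where $\phi$ and its derivatives decay exponentially and $\p^\beta N_0=O(|y|^{-2-|\beta|})$; see also \cite[Section 2.2]{Yin}. After a dilation, each gives a profile $\Phi=\phi I$. We work with radial scalar fields, $E=\psi e_1$. Then $\ker H_0=\C\phi$ since $\phi>0$, and the proof above applies with the quadrupole variables deleted. Precisely, put $\om=Z=g=\xi=b=0$ and $BG=2\phi R_0(G\phi)$, and omit the constraint in \eqref{eq:G} and the components $f_3,f_4,f_5$. The remaining finite dimensional equations are $-(\gamma+ia)c=f_1$ and $c^2-1=f_2$. They are nondegenerate at $(c,\gamma,a)=(1,0,0)$, and the mass balance removes $a$. In the present section take $\vartheta_2=x_2=x_3=0$, $X=\ep d\in\C$, $\M=0$ and $\ell_1(X)=\operatorname{Im}X$. There are then no growing directions.
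\end{proof}

\end{document}
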